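\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Fol}{\mathrm{Fol}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\inv}{\mathrm{inv}}

\title{Spaces of tight contact structures near convex surfaces\\ and on Seifert manifolds}
\author{Claude}
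\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Eliashberg and Mishachev proved that the tight contact structures on $\R^3$ which are standard at infinity form a contractible space. We extend this theorem from $\R^2\times\R$ to the isotopy class of the invariant contact structure on $\Sigma\times\R$, where $\Sigma$ is a tight convex surface other than the sphere. We also determine the homotopy type of the whole space of universally tight contact structures with a Legendrian fiber of zero twisting on an aspherical $3$-manifold with a circle action: it is a space of multicurves on the base. As applications we compute the corresponding contactomorphism groups, and a component of the space of Legendrian embeddings of every negative torus knot.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A contact structure on a $3$-manifold is {\em tight} if it has no overtwisted disc, and {\em universally tight} if its lift to the universal cover is tight. Y.~Eliashberg and N.~Mishachev \cite{EM21} proved that the space of tight contact structures on $\R^3$ which coincide with $\zeta_0=\{dz-y\,dx=0\}$ outside a compact set is contractible. The structure $\zeta_0$ is invariant under translations in $x$. In this paper we extend their theorem to a large class of contact manifolds with a one-parameter group of symmetries.

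Our manifolds are oriented, and are either closed or interiors of compact manifolds. Contact structures are positive and co-oriented. Given a contact structure $\zeta$ outside a compact set, another one is {\em standard at infinity} if it coincides with $\zeta$ outside a possibly larger compact set. For a compact family this set is required to be independent of the parameter. Contractibility and homotopy equivalence are meant in the weak sense.

Let $\zeta=\{\alpha=0\}$ be invariant under a proper action of $\R$ or $S^1$ without fixed points, with generator $Z$ and orbit space $\Sigma$. We take $\alpha$ invariant, so that $u=\alpha(Z)$ is a function on $\Sigma$. The {\em dividing set} $\Gamma(\zeta)=\{u=0\}$ is the set of Legendrian orbits. It is a {\em signed multicurve}, i.e.\ a properly embedded $1$-manifold whose complementary regions carry alternating signs. We say that it {\em reaches every end} if it meets every neighborhood of every end of $\Sigma$. For closed $\Sigma$ this condition is empty.

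The next two theorems are our main results.

\begin{thm}\label{thm:convex}
Let $\Sigma\ne S^2$ be a connected surface, and $\zeta$ a tight $\R$-invariant contact structure on $\Sigma\times\R$ whose dividing set reaches every end. Then the component of $\zeta$ in the space of standard at infinity contact structures on $\Sigma\times\R$ is contractible.
\end{thm}

When $\Sigma=\R^2$ and the dividing set is a line, this component consists of all standard at infinity tight structures \cite{El92}, and the statement is the theorem of \cite{EM21}. That case is an input of our proof.

Now let $V$ be a connected $3$-manifold with an effective circle action without fixed points. Then $\Sigma=V/S^1$ is an oriented orbifold with finitely many cone points. We consider two situations.
\begin{itemize}
\item[(O)] $V$ is open, and we are given near infinity an invariant contact structure $\zeta$ whose dividing set reaches every end. We denote by $\UT(V)$ the space of all standard at infinity universally tight contact structures.
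\item[(C)] $V$ is closed and aspherical. We denote by $\UT(V)$ the space of universally tight contact structures which have a Legendrian fiber of zero twisting. This means a Legendrian knot which, with its contact framing, is isotopic to a regular orbit framed by the nearby orbits.
\end{itemize}
Denote by $\Div(\Sigma)$ the space of non-empty signed multicurves which avoid the cone points and, in case (O), coincide with $\Gamma(\zeta)$ outside a compact set. A multicurve is {\em essential} if none of its closed components bounds a disc with at most one cone point. Essential multicurves form a subspace $\Div_\ess(\Sigma)$.

\begin{thm}\label{thm:seifert}
In cases {\rm (O)} and {\rm (C)} the inclusion into $\UT(V)$ of its subspace of $S^1$-invariant structures is a homotopy equivalence, and
$$\UT(V)\simeq\Div_\ess(\Sigma).$$
Every component of this space is contractible, unless $\Sigma$ is the torus without cone points, in which case every component is homotopy equivalent to a circle.
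\end{thm}

For free actions on open manifolds this describes the space of {\em all} tight structures.

\begin{cor}\label{cor:all}
Let $V=\Sigma\times S^1$ be as in {\rm (O)}. Then the space of standard at infinity tight contact structures on $V$ is homotopy equivalent to the discrete set $\pi_0\Div_\ess(\Sigma)$.
\end{cor}

Denote by $\Diff(M)$ the group of compactly supported diffeomorphisms of $M$, and by $\Diff(M,\xi)$ its subgroup of contactomorphisms. By Gray's theorem, $f\mapsto f_*\xi$ is a Serre fibration of $\Diff(M)$ over a union of components of the space of contact structures, with fiber $\Diff(M,\xi)$. Hence the two theorems have the following consequence.

\begin{cor}\label{cor:groups}
Let $(M,\xi)$ be either $(\Sigma\times\R,\zeta)$ as in Theorem \ref{thm:convex}, or $(V,\xi)$ with $\xi\in\UT(V)$ and $\Sigma\ne T^2$. Then $\Diff(M,\xi)\to\Diff(M)$ is a homotopy equivalence onto a union of components. In particular, a contactomorphism which is smoothly isotopic to the identity is contact isotopic to it.
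\end{cor}

By the results of A.~Hatcher and N.~Ivanov \cite{Ha76,Ha83,Iv76}, the identity component of $\Diff(M,\xi)$ is therefore contractible if $M$ is open, and is homotopy equivalent to $S^1$ if $M$ is closed and its base is hyperbolic.

Here is an application to the standard sphere $S^3\subset\C^2$. For coprime $p,q\ge2$ the action $(z,w)\mapsto(e^{ip\theta}z,e^{-iq\theta}w)$ preserves the contact structure. Its Legendrian orbits are negative torus knots with Thurston--Bennequin invariant $-pq$.

\begin{cor}\label{cor:knots}
The component of such an orbit in the space of Legendrian embeddings $S^1\to S^3$ is homotopy equivalent to $\mathrm U(2)$.
\end{cor}

On the level of $\pi_0$, Theorem \ref{thm:seifert} for circle bundles is due to E.~Giroux \cite{Gi01} and K.~Honda \cite{Ho00b}, building on the work of R.~Lutz \cite{Lu77}; see P.~Massot \cite{Ma08} for Seifert manifolds. For $T^3$ the fundamental group was computed by H.~Geiges and M.~Klukas \cite{GK14}.

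The closest parametric results are those of E.~Fern\'andez, J.~Mart\'inez-Aguinaga and F.~Presas \cite{FMP}. Starting from \cite{EM21}, they treat standard handlebodies, $S^1\times S^2$, and Legendrian circle bundles over surfaces with boundary. Their results include Corollary \ref{cor:all} when $\Sigma=\R^2$ and the dividing set is a line. Fern\'andez and H.~Min \cite{FM} used the same method for Legendrian Seifert fibered links, leaving aside the negative torus knots. In these papers one cuts along surfaces whose dividing set is forced. In zero twisting the dividing set of a vertical annulus or torus is not forced, since the surface can always be folded. Accordingly, our argument keeps track of all possible dividing sets at once.

We do not treat the components of negative twisting on closed manifolds, nor the virtually overtwisted ones. On a circle bundle which carries no contact structure transverse to the fibers, negative twisting does not occur \cite{Gi01}. For such a bundle $\UT(V)$ is the space of all universally tight structures.

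\subsubsection*{Outline of the proof and organization of the paper}

Invariant contact structures are easy to understand in families: their space is equivalent to the space of dividing sets. This is recalled in Section \ref{sec:invariant}. The problem is to make an arbitrary family invariant.

The first ingredient is a cutting procedure, described in Section \ref{sec:cutting}. We do not try to make one surface convex for all values of the parameter. Instead we take many parallel copies of the surface, and arrange that for each value at least one copy is convex. The use of parallel copies goes back to Hatcher and Ivanov; for contact structures compare \cite{GM17,FMP}.

The second ingredient is the case of the solid torus, Lemma \ref{lm:solid}. There the dividing set of a meridian disc is forced, and we can cut down to balls and apply \cite{EM21}.

The last ingredient is Lemma \ref{lm:step}. A convex vertical annulus may have many dividing sets, but each of them is realized by an invariant structure. So the cutting procedure can be applied simultaneously to invariant and to arbitrary structures, and the results can be compared by induction. The theorems are proved in Section \ref{sec:proofs}, where Theorem \ref{thm:convex} is deduced from Theorem \ref{thm:seifert}.

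\section{Invariant contact structures}\label{sec:invariant}

The material of this section is essentially contained in \cite{Lu77,Gi01}. We include proofs because we need relative and parametric statements. Throughout, $V$ is a connected $3$-manifold with an effective circle action without fixed points. If $V$ is open, it is equipped with $\zeta$ as in (O).

\subsection{Invariant structures and dividing sets}

Let $\Inv(V)$ be the space of invariant contact structures which are standard at infinity and have non-empty dividing set. A Legendrian orbit is regular, because its stabilizer acts on the normal plane by rotations which preserve a co-oriented line. Near such an orbit there are coordinates $(x,y,\theta)$ in which
\begin{equation}\label{eq:model}
Z=\p_\theta,\qquad \xi=\{dx+y\,d\theta=0\}.
\end{equation}

\begin{lemma}\label{lm:lutz}
The map $\Gamma:\Inv(V)\to\Div(\Sigma)$ is a homotopy equivalence.
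\end{lemma}

\begin{proof}
Fix an invariant $1$-form $\eta$ with $\eta(Z)=1$. An invariant $1$-form can be written as $\alpha=u\eta+\beta$, where $u$ and $\beta$ are defined on $\Sigma$. The contact condition is
\begin{equation}\label{eq:contact}
u^2d\eta+u\,d\beta+\beta\wedge du>0.
\end{equation}
The functions $u$ which define a given signed multicurve $\Gamma$ form a convex set. For a fixed $u$, the condition \eqref{eq:contact} on $\beta$ is open and convex. Using a partition of unity on the parameter space, it is therefore enough to find one solution $\beta$ for each $u$.

Choose a large connected compact subsurface $\Sigma'$ which meets $\Gamma$ and whose boundary is transverse to $\Gamma$. Outside $\Sigma'$ and near $\p\Sigma'$ the form $\beta$ is prescribed. Extend it to a neighborhood of $\Gamma$ so that $\beta\wedge du>0$ along $\Gamma$. Away from $\Gamma$, condition \eqref{eq:contact} reads $d\eta+d(\beta/u)>0$. Let $R_\eps$ be a component of $\Sigma'\cap\{|u|\ge\eps\}$, where $\eps$ is small. The form $\beta/u$ extends from a neighborhood of $\p R_\eps$ to a solution on $R_\eps$ as soon as
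$$\int_{R_\eps}d\eta+\int_{\p R_\eps}\beta/u>0.$$
A part of $\p R_\eps$ runs along $\Gamma$, and its contribution is at least $c/\eps$ for some $c>0$. The other contributions are $O(|\log\eps|)$. So the inequality holds for small $\eps$.
\end{proof}

We will use the following classical fact about surfaces, see \cite{Gr73}.

\begin{lemma}\label{lm:curves}
The components of $\Div_\ess(\Sigma)$ are contractible if $\Sigma\ne T^2$. On $T^2$ each component is homotopy equivalent to the circle of translates of an equally spaced linear multicurve.
\end{lemma}

\subsection{Tightness}

\begin{lemma}\label{lm:tight}
Let $\xi\in\Inv(V)$.
\begin{enumerate}
\item[(i)] Suppose that $\Sigma$ has no cone points, that $\Gamma(\xi)$ is disconnected, and that one of its components bounds a disc. Then $\xi$ is overtwisted.
\item[(ii)] If $V=S^2\times S^1$ with the product action and $\Gamma(\xi)$ is connected, then $\xi$ is universally tight.
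\item[(iii)] In cases {\rm (O)} and {\rm (C)}, $\xi$ is universally tight if and only if $\Gamma(\xi)$ is essential.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $D$ be an innermost disc bounded by a component of $\Gamma(\xi)$. The region $R$ adjacent to $D$ is also adjacent to another component. Trivialize the fibration over a disc which contains $D$ and reaches that component, and write $\alpha=u\,d\theta+\beta$ there. Consider $\int_\gamma\beta/u$ for curves $\gamma\subset R$ parallel to $\p D$. This integral tends to $-\infty$ when $\gamma$ approaches $\p D$. It tends to $+\infty$ when an arc of $\gamma$ approaches the other component. So it vanishes for some $\gamma$, which then lifts to a Legendrian unknot. The field $Z$ is transverse to $\xi$ along this unknot and to a disc which spans it. Hence the unknot has Thurston--Bennequin invariant $0$, which is impossible in a tight manifold \cite{El92}.

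(ii) By Lemma \ref{lm:lutz}, $\xi$ is isotopic to the standard structure on $S^2\times S^1$.

(iii) The universal orbifold cover $\wt\Sigma$ is a plane, and $V$ is covered by $\wt\Sigma\times S^1$. The lifted dividing set has a closed component if and only if $\Gamma(\xi)$ is not essential. It is non-compact, so in that case the argument of (i) shows that the lift is overtwisted. Otherwise the lifted dividing set meets any large disc in a system of arcs, which can be completed to a single circle on $S^2$. By Lemma \ref{lm:lutz} the structure over the disc extends to a structure as in (ii). Hence its lift to $\wt\Sigma\times\R$ is tight.
\end{proof}

\subsection{Legendrian curves transverse to the orbits}

A curve or a surface in $V$ is {\em vertical} if it is a union of regular orbits. The slope of the orbits on a vertical torus is also called vertical.

\begin{lemma}\label{lm:ruling}
Let $\gamma$ be a simple closed curve in the regular part of $\Sigma$, and let $\xi$ be invariant over a neighborhood of $\gamma$. Suppose that $\gamma$ meets $\Gamma(\xi)$, and does so transversely. Given a non-vertical slope, there is a $C^0$-small isotopy of $\gamma$ after which the torus over $\gamma$ is foliated by closed Legendrian curves of this slope. These curves are transverse to the orbits and are permuted by the action.
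\end{lemma}

\begin{proof}
Near each point of $\gamma\cap\Gamma(\xi)$ use the coordinates \eqref{eq:model} and make $\gamma$ a segment $\{x=\mathrm{const}\}$. Then $\gamma$ has smooth Legendrian lifts transverse to the orbits, with $\theta$ constant on these segments. Their slope is determined by the total displacement along the orbits, which is a real number. Near one of the crossings insert a detour which moves by $\delta$ in the $x$-direction at height $y=\eps$, and moves back at a fixed small height $y_0>\eps$. This changes the displacement by $\delta(1/y_0-1/\eps)$, which can be any real number while $\delta$ stays small.
\end{proof}

\section{Cutting families along convex surfaces}\label{sec:cutting}

In this section $V'\subset V$ is an open subset. We consider contact structures on $V$ which are {\em supported in $V'$}, i.e.\ equal to $\zeta$ outside a compact subset of $V'$. If $V$ is closed, we take $V'=V$. Let $X$ be a union of components of the space of such structures.

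\subsection{Convex surfaces}

A {\em cutting surface} is a compact oriented surface $F\subset V$ with $F\cap V'=\Int F$. If $\p F\ne\varnothing$, we require the following.
\begin{itemize}
\item[-] The boundary is Legendrian, and the singular points and closed leaves of the characteristic foliation which lie on it are non-degenerate.
\item[-] A contact vector field transverse to $F$ is fixed near $\p F$, and its flow keeps $\Int F$ inside $V'$ for a short time.
\end{itemize}
We call $F$ {\em convex} if the germ of this field along $\p F$ extends to a contact vector field transverse to $F$. This depends only on the characteristic foliation. Let $\Fol(F)$ be the space of characteristic foliations with this property and with the given germ along $\p F$.

Given disjoint cutting surfaces $F_1,\dots,F_N$, let $X_i\subset X$ consist of the structures for which $F_i$ is convex. For a non-empty $T\subset\{1,\dots,N\}$ put
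$$X_T=\bigcap_{i\in T}X_i,\qquad F_T=\bigcup_{i\in T}F_i.$$
The next lemma summarizes Giroux's theory \cite{Gi91}. See \cite[\S3]{Ho00a} for surfaces with boundary, and \cite{GM17,FMP} for families.

\begin{lemma}\label{lm:giroux}
\begin{enumerate}
\item[(i)] $X_i$ is open and dense in $X$.
\item[(ii)] Passing to the dividing set is a homotopy equivalence from $\Fol(F)$ onto a union of components of the space of signed multicurves on $F$ with the given ends. If the contact structure is tight and $F\ne S^2$, no closed dividing curve bounds a disc.
\item[(iii)] The restriction map $X_T\to\Fol(F_T)$ is a Serre fibration. Its fiber is homotopy equivalent to the subspace of structures having a prescribed germ along $F_T$ which induces the given foliation.
\end{enumerate}
\end{lemma}

Let us recall why (iii) holds with supports in $V'$. Since $\p F$ is Legendrian, cutting off the transverse contact field identifies an arbitrarily thin neighborhood of $\Int F$ with $\Int F\times\R$, carrying an invariant form $\beta_0+v_0\,dz$. Let $\beta_s$ be a path in $\Fol(F)$. The functions $v$ for which $\beta_s+v\,dz$ is contact, and which equal $v_0$ near $\p F$, form a non-empty convex set. So we can choose a path $v_s$ of them. Let $\chi:\R\to[0,1]$ have compact support and equal $1$ near $0$. For large $L$ the forms
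$$\beta_{s\chi(z/L)}+v_{s\chi(z/L)}\,dz$$
are contact, and they lift the path. All of this can be done with compact parameters. The statement about the fiber is the parametric form of the fact that the characteristic foliation determines the germ.

\subsection{Parallel surfaces}

\begin{lemma}\label{lm:parallel}
Let $\Lambda\subset\R^d$ be compact and $N\ge2^d$. Any family $\Lambda\to X$ can be moved into $X_1\cup\dots\cup X_N$ by an arbitrarily small homotopy. The homotopy can be chosen constant on a closed subset of $\Lambda$ which is already mapped to this union.
\end{lemma}

\begin{proof}
Let $\alpha_\lambda$ be contact forms for the family, independent of $\lambda$ outside a compact subset of $V'$. Fix cut-off functions $\chi_i$ with disjoint supports, such that $\chi_i=1$ near $F_i$. Divide $\R^d$ into small cubes, and color them by the parities of their coordinates. This uses $2^d$ colors, and cubes of the same color are disjoint.

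For a cube $Q$ of color $i$ which meets $\Lambda$, take $\lambda_Q\in Q\cap\Lambda$. Choose a form $\alpha_Q$ close to $\alpha_{\lambda_Q}$ which defines a structure in $X_i$. Choose also a cut-off function $\rho_Q$ which equals $1$ on $Q$ and is supported near $Q$. The forms
$$\alpha_\lambda+s\sum_Q\rho_Q(\lambda)\,\chi_{i(Q)}\,(\alpha_Q-\alpha_\lambda),\qquad s\in[0,1],$$
are as close to $\alpha_\lambda$ as we wish if the cubes are small. In particular they are contact. For $s=1$ and $\lambda\in Q$ the form equals $\alpha_Q$ near $F_{i(Q)}$. The relative version follows by cutting off the homotopy, because the union of the $X_i$ is open.
\end{proof}

The sets $X_T$ will be assembled by means of a standard fact, see \cite[\S6.7]{tD08}.

\begin{lemma}\label{lm:cover}
Let $A=\bigcup A_i$ and $B=\bigcup B_i$ be finite open covers, and $f:A\to B$ a map with $f(A_i)\subset B_i$. If $f:\bigcap_{i\in T}A_i\to\bigcap_{i\in T}B_i$ is a homotopy equivalence for every non-empty $T$, then $f$ is a homotopy equivalence. In particular, if all these intersections of the $A_i$ are contractible, then so is $A$.
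\end{lemma}

Finally, we need the theorem of Eliashberg and Mishachev in the following form.

\begin{lemma}[\cite{EM21}]\label{lm:ball}
For any contact structure given near infinity in an open $3$-ball, the space of its tight extensions is empty or contractible.
\end{lemma}

Indeed, the support of a compact family of tight extensions is enclosed by a convex sphere, whose dividing set is connected. By Giroux's flexibility theorem we may assume that its characteristic foliation is that of a round sphere in $(\R^3,\zeta_0)$. Then \cite[Theorem 1.1]{EM21} applies to the ball which it bounds.

\section{The solid torus}\label{sec:solid}

Let $V$ be as in (O) or (C). Fix an orbifold covering $\wh\Sigma\to\Sigma$ such that $\wh\Sigma$ has no cone points, for instance the universal one. It induces a covering $\wh V\to V$, and the circle acts freely on $\wh V$. Let $\TT(V)$ be the space of standard at infinity contact structures whose lift to $\wh V$ is tight. For invariant open subsets of $V$ we always use the restriction of this covering.

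The goal of this section and the next one is the following proposition.

\begin{prop}\label{prop:open}
In case {\rm (O)} the inclusion $\Inv(V)\cap\TT(V)\to\TT(V)$ is a homotopy equivalence.
\end{prop}

The conclusion is inherited by any union of components of $\TT(V)$. By Gray's theorem, the structures in $\TT(V)$ which are supported in an open subset $V'$ form a union of components of $\TT(V')$. Hence, in order to deform a given compact family, we may replace $V$ by any invariant open subset which contains the support of the family and again satisfies (O).

A {\em chord diagram} is a system of disjoint arcs in a disc with prescribed ends, considered up to isotopy. The following observation is well known, cf.\ \cite{HKM08}.

\begin{lemma}\label{lm:meander}
Let $\Delta\ne\Delta'$ be chord diagrams with the same ends. Then there is a chord diagram $\Delta''$ in the complementary disc of $S^2$ such that $\Delta\cup\Delta''$ is connected and $\Delta'\cup\Delta''$ is not.
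\end{lemma}

\begin{proof}
We use induction on the number $n\ge2$ of chords. Let $c$ be a chord of $\Delta'$ which joins adjacent points $i$ and $i+1$.

If $c$ is not a chord of $\Delta$, join $i$ to $i+1$ in $\Delta''$. This turns $\Delta$ into a diagram with $n-1$ chords, which we complete to a single circle. On the other hand $\Delta'\cup\Delta''$ has a component passing only through $i$ and $i+1$.

If $c$ is a chord of $\Delta$, join $i+1$ to $i+2$ in $\Delta''$. The effect on both diagrams is to delete $c$. They remain distinct, and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{lm:solid}
Proposition \ref{prop:open} holds if $\Sigma$ is an open disc with at most one cone point.
\end{lemma}

\begin{proof}
Let $p\ge1$ be the order of the cone point. We may assume that $\wh\Sigma$ is the $p$-fold cover. By Lemma \ref{lm:ruling}, any compact set lies in an invariant open solid torus $V'$ whose boundary crosses the Legendrian orbits and is foliated by Legendrian meridians. It suffices to treat $V'$.

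Span one of these meridians by a generic disc $D$ transverse to the orbits and invariant under $\Z/p\subset S^1$. Its translates $D_\theta$, $0\le\theta<2\pi/p$, are disjoint cutting surfaces, with $Z$ as the fixed vector field. Each is identified with the $p$-fold cover of the base of $V'$. If $D_\theta$ is convex for a tight structure, its dividing set is a chord diagram.

Call a chord diagram {\em symmetric} if it is invariant under $\Z/p$. A symmetric diagram has no invariant chord when $p>1$, because the rotation preserves signs. So symmetric diagrams correspond to isotopy classes of multicurves without closed components on the base of $V'$. By Lemmas \ref{lm:lutz}--\ref{lm:tight}, the space $\Inv(V')\cap\TT(V')$ has one component for each symmetric diagram $\Delta$, and this component is contractible. Choose a structure $\xi_\Delta$ in it.

{\bf Step 1.} {\em If $\xi$ is tight and $D_\theta$ is convex with a symmetric dividing set $\Delta$, then $\xi$ lies in the component of $\xi_\Delta$.}

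By Lemma \ref{lm:giroux} we can deform $\xi$ until it equals $\xi_\Delta$ near $D_\theta$. The complement of $D_\theta$ in $V'$ is a ball, and Lemma \ref{lm:ball} applies.

{\bf Step 2.} {\em If $p=1$, the dividing set of a convex disc $D_\theta$ depends only on the component of $\xi$ in $\TT(V')$.}

All diagrams are now symmetric. By Step 1 we must show that $\xi_\Delta$ and $\xi_{\Delta'}$ lie in different components when $\Delta\ne\Delta'$. Take $\Delta''$ from Lemma \ref{lm:meander}, and use Lemma \ref{lm:lutz} to attach to $V'$ an invariant solid torus with dividing set $\Delta''$, so as to get $S^2\times S^1$. By Lemma \ref{lm:tight} the extension of $\xi_\Delta$ is tight, and that of $\xi_{\Delta'}$ is overtwisted.

{\bf Step 3.} {\em For any $p$, the dividing set of a convex disc $D_\theta$ is symmetric, and depends only on the component of $\xi$ in $\TT(V')$.}

The lift of $\xi$ to the $p$-fold cover of $V'$ is tight, so Step 2 applies to it. The dividing sets of the $p$ lifts of $D_\theta$ project to the $p$ rotated copies of one diagram. By Step 2 these copies coincide, and they depend neither on $\theta$ nor on $\xi$ within its component.

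By Lemma \ref{lm:giroux}(i) and Steps 1 and 3, every component $X$ of $\TT(V')$ contains exactly one of the structures $\xi_\Delta$.

{\bf Step 4.} {\em $X$ is contractible.}

Take $N$ of the discs $D_\theta$ as the surfaces $F_i$. By Step 3 and Lemma \ref{lm:giroux}, $X_T$ fibers over a single component of $\Fol(F_T)$, and this component is contractible. The fiber through $\xi_\Delta$ is equivalent to a non-empty union of components of the space of tight structures on the balls which make up $V'\setminus F_T$. By Lemma \ref{lm:ball} it is contractible. Thus all the spaces $X_T$ are contractible, and by Lemma \ref{lm:cover} so is $X_1\cup\dots\cup X_N$. Since $N$ is arbitrary, Lemma \ref{lm:parallel} shows that every sphere in $X$ is null-homotopic.
\end{proof}

\section{Vertical annuli and tori}\label{sec:vertical}

\subsection{The comparison lemma}

Let $a_1,\dots,a_N$ be disjoint parallel curves in the regular part of $\Sigma$, and $F_1,\dots,F_N$ the vertical surfaces over them. We assume that these are cutting surfaces for an invariant open set $V'\subset V$. Let $X\subset\TT(V)$ be a union of components of the space of structures supported in $V'$. We consider two cases.
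\begin{itemize}
\item[(a)] The $a_i$ are compact arcs with ends on $\Gamma(\zeta)$. They are transverse to $\Gamma(\zeta)$ at the ends, and leave both ends into the positive region. The components of $\p F_i$ are then non-degenerate closed leaves. We take the fixed vector fields near them to be invariant.
\item[(b)] The $a_i$ are closed. For every $\xi\in X$, every convex torus isotopic to $F_i$ has dividing curves of vertical slope.
\end{itemize}

\begin{lemma}\label{lm:step}
Suppose that for every non-empty $T$ Proposition \ref{prop:open} holds for the components of $V'\setminus F_T$, with any structure at infinity as in {\rm (O)}. If $N\ge2^d$, then the pair $(X,\,X\cap\Inv(V))$ is $d$-connected.
\end{lemma}

\begin{proof}
Put $I=X\cap\Inv(V)$. Let $I_i\subset I$ consist of the structures whose dividing set is transverse to $a_i$, and put $I_T=\bigcap_{i\in T}I_i$.

The dividing set of a structure in $I$ always meets $a_i$. This is clear in case (a). In case (b) the characteristic foliation of $F_i$ would otherwise be transverse to the orbits, and a small convex perturbation of $F_i$ would have non-vertical dividing curves.

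{\em Invariant foliations.} Let $s$ be a coordinate on $a_i$. A structure in $I_i$ induces on $F_i$ a foliation
$$u(s)\,d\theta+b(s)\,ds=0,$$
where $u$ has zeros and all of them are simple. Let $\Fol^\inv(F_i)$ be the space of such foliations, with the given germ along $\p F_i$. They are convex. The circles over the zeros of $u$ lie in the positive or negative region of $F_i$ according to the sign of $u'$, and there is one vertical dividing curve between any two consecutive zeros. In particular $I_i\subset X_i$. Recording the zeros and signs of $u$ gives a homotopy equivalence from $\Fol^\inv(F_i)$ to the space $\Conf(a_i)$ of such signed configurations.

We claim that $\Fol^\inv(F_i)\to\Fol(F_i)$ is a homotopy equivalence onto a union of components which contains the image of $X_i$.

In case (a) the two boundary leaves lie in regions of opposite signs. So for a tight structure the dividing set of $F_i$ consists of an odd number $2j+1$ of parallel essential circles. This dividing set is realized exactly by the invariant foliations for which $u$ has $2j$ interior zeros. For each $j\ge0$ the corresponding components of both spaces are contractible.

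In case (b) the dividing set consists of $2j>0$ circles of vertical slope. It is realized exactly by the invariant foliations for which $u$ has $2j$ zeros. By Lemmas \ref{lm:curves} and \ref{lm:giroux}(ii), the corresponding components of both spaces are equivalent to the circle of translates of an equally spaced configuration. This proves the claim.

{\em Comparison of fibers.} Consider the commutative square
$$\begin{array}{ccc}
I_T&\longrightarrow&X_T\\
\downarrow&&\downarrow\\
\Fol^\inv(F_T)&\longrightarrow&\Fol(F_T).
\end{array}$$
Fix a foliation in $\Fol^\inv(F_T)$ and an invariant contact germ along $F_T$ which induces it. Together with $\zeta$, this germ defines an invariant structure at infinity on $W=V'\setminus F_T$. Its dividing set reaches every end, because it crosses each of the curves $a_i$, $i\in T$. Let $Y\subset\TT(W)$ consist of the structures whose extension to $V$ belongs to $X$. This is a union of components of $\TT(W)$.

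By Lemma \ref{lm:giroux}(iii), $Y$ is equivalent to the homotopy fiber of the right arrow. By the proof of Lemma \ref{lm:lutz}, the left arrow is equivalent to the fibration which sends a multicurve transverse to the curves $a_i$, $i\in T$, to its intersection with them. Lemma \ref{lm:lutz}, applied to $W$, therefore identifies its homotopy fiber with $Y\cap\Inv(W)$. By assumption the inclusion $Y\cap\Inv(W)\to Y$ is a homotopy equivalence. Together with the claim, this shows that $I_T\to X_T$ is a homotopy equivalence. By Lemma \ref{lm:cover}, so is
\begin{equation}\label{eq:unions}
I_1\cup\dots\cup I_N\longrightarrow X_1\cup\dots\cup X_N.
\end{equation}

{\em Conclusion.} Take a map $(D^m,\p D^m)\to(X,I)$ with $m\le d$. The sets $I_i$ are open and dense in $I$, so the proof of Lemma \ref{lm:parallel} works within $I$, with invariant cut-off functions. Use it to move $\p D^m$ into $\bigcup I_i$. Then use Lemma \ref{lm:parallel} to move $D^m$ into $\bigcup X_i$, keeping the boundary fixed. Since \eqref{eq:unions} is a homotopy equivalence, the map can now be compressed into $I$.
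\end{proof}

\subsection{Open manifolds}

\begin{proof}[Proof of Proposition \ref{prop:open}]
We use induction on the least number of disjoint proper arcs which cut $\Sigma$ into discs with at most one cone point. If this number is zero, apply Lemma \ref{lm:solid}. Otherwise let $a$ be an arc of a minimal system.

Consider a map $(D^d,\p D^d)\to(\TT(V),\Inv(V)\cap\TT(V))$. Its support lies over a compact core $K\subset\Sigma$. Since $\Gamma(\zeta)$ reaches every end, we can isotope $a$ so that each of its two tails crosses $\Gamma(\zeta)$ transversely at a point beyond $K$. We can choose the direction of these crossings so that $a$, followed inwards, enters the positive region.

Take $N=2^d$ close parallel copies of $a$. The $i$-th copy consists of a compact arc $a_i$ between the two chosen crossings, and of two closed rays disjoint from $K$. Let $V'$ be the preimage of the complement of all these rays. It is equivariantly diffeomorphic to $V$, it satisfies (O), and it contains the support of our family. Let $X$ be the space of structures in $\TT(V)$ supported in $V'$.

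We are in case (a). The base of each component of $V'\setminus F_T$ is a disc or is diffeomorphic to a component of $\Sigma\setminus a$. So the induction hypothesis applies to it. By Lemma \ref{lm:step} the family can be compressed into the space of invariant structures.
\end{proof}

\subsection{Tori with vertical dividing curves}

Suppose now that $V$ is as in (C). Let $c\subset\Sigma$ be an essential simple closed curve. It has infinite order in the orbifold fundamental group, and the corresponding cover of $\Sigma$ is an open annulus without cone points. We say that $c$ {\em crosses} a multicurve $\Gamma$ if some component of the lift of $\Gamma$ to this annulus joins its two ends. Every non-empty essential multicurve is crossed by some $c$: in a metric of constant curvature, take a simple closed curve whose geodesic representative crosses that of a component of $\Gamma$.

\begin{lemma}\label{lm:tori}
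Let $\xi\in\Inv(V)$ be universally tight, and suppose that $c$ crosses $\Gamma(\xi)$. Then every convex torus $F$ isotopic to the vertical torus over $c$ has dividing curves of vertical slope.
\end{lemma}

\begin{proof}
Pass to the cover associated with $c$. The torus $F$ lifts to the interior of $A\times S^1$, where $A$ is a large compact annulus with boundary transverse to the lifted dividing set. This dividing set has no contractible component, and it contains an arc joining the two boundary circles of $A$. So it meets $A$ in arcs only. Both boundary tori of $A\times S^1$ are convex, with vertical dividing curves.

Attach a disc with a chord diagram to one boundary circle of $A$, without creating closed curves. To do this, repeatedly join the end of an arc which traverses $A$ to an adjacent end of an arc which does not. When only traversing arcs are left, pair their ends by any chord diagram. By Lemmas \ref{lm:lutz} and \ref{lm:tight}(iii), we have embedded $A\times S^1$ in a tight solid torus.

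Suppose that the dividing slope $\sigma$ of $F$ is not vertical. In a tight thickened torus with convex boundary, every rational slope between the two boundary slopes is the dividing slope of a convex torus parallel to the boundary \cite[Proposition 4.16]{Ho00a}. Apply this on both sides of $F$. The slope turns from vertical to $\sigma$, and then in the same direction from $\sigma$ to vertical. So every rational slope occurs, including the meridian of our solid torus. A Legendrian curve parallel to the dividing set of the corresponding torus is an unknot with Thurston--Bennequin invariant $0$. This contradicts tightness.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:seifert}]
Let $\wh\Sigma$ be the universal cover. Then $\UT(V)$ is a union of components of $\TT(V)$. We show first that
\begin{equation}\label{eq:main}
\Inv(V)\cap\UT(V)\longrightarrow\UT(V)
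\end{equation}
is a homotopy equivalence. In case (O) this follows from Proposition \ref{prop:open}.

In case (C), let $X$ be a component of $\UT(V)$. It contains a structure for which a regular orbit $L$ is Legendrian of zero twisting. By the neighborhood theorem we may assume that this structure has the form \eqref{eq:model} near $L$. Its restriction to $V\setminus L$ belongs to $\TT(V\setminus L)$. By Proposition \ref{prop:open}, $X$ contains a structure $\xi\in\Inv(V)$. The multicurve $\Gamma(\xi)$ is essential by Lemma \ref{lm:tight}(iii).

Choose a curve $c$ which crosses $\Gamma(\xi)$, and let $a_1,\dots,a_N$ be parallel copies of $c$. By Lemma \ref{lm:tori} and Gray's theorem we are in case (b) of Section \ref{sec:vertical}. Proposition \ref{prop:open} and Lemma \ref{lm:step} show that the pair $(X,X\cap\Inv(V))$ is $d$-connected for every $d$. So \eqref{eq:main} is a homotopy equivalence.

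Every invariant structure in $X$ belongs to $\Inv(V)$. Indeed, if its dividing set were empty, a convex perturbation of the torus over $c$ would have non-vertical dividing curves.

Finally, by \eqref{eq:model} a Legendrian orbit has zero twisting. So Lemmas \ref{lm:lutz} and \ref{lm:tight}(iii) identify the left side of \eqref{eq:main} with $\Div_\ess(\Sigma)$. Its components are described by Lemma \ref{lm:curves}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Take $\wh\Sigma=\Sigma$, so that $\TT(V)$ is the space of all standard at infinity tight structures. By Lemma \ref{lm:tight}(i) and (iii), an invariant structure is tight if and only if its dividing set is essential. Now apply Proposition \ref{prop:open} and Lemmas \ref{lm:lutz} and \ref{lm:curves}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
The dividing set of $\zeta$ is non-empty, and it is essential by Lemmas \ref{lm:tight}(i) and \ref{lm:giroux}(ii). For every $L>0$ the structure $\zeta$ descends to $V_L=\Sigma\times\R/L\Z$, where it belongs to $\UT(V_L)$.

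Suppose first that $\Sigma=T^2$. By Lemma \ref{lm:lutz} and the equivariant Gray theorem, there are coordinates $(x,y,z)$ on $T^2\times\R$ in which $\zeta=\{\cos(jx)\,dz+\sin(jx)\,dy=0\}$. This structure is invariant under the circle of translations in $y$. The base of that action is an open annulus, and the dividing set consists of lines joining its two ends. So the claim follows from case (O) of Theorem \ref{thm:seifert}.

Let now $\Sigma\ne T^2$. The identity component of $\Diff(\Sigma\times\R)$ is contractible \cite{Ha76,Ha83,Iv76}. Let $G$ be its intersection with $\Diff(\Sigma\times\R,\zeta)$. By Gray's fibration it suffices to show that $G$ is contractible.

Let $f_\lambda$, $\lambda\in S^m$, be a based family in $G$, where $m\ge0$. Choose a smooth based null-homotopy of it. Conjugation by translations acts trivially on the homotopy groups of $\Diff(\Sigma\times\R,\zeta)$. So we may assume that the null-homotopy is supported in $\Sigma\times(0,L)$, and view it as a null-homotopy in $\Diff(V_L)$. By Theorem \ref{thm:seifert} and Gray's fibration for $V_L$, it can be deformed, relative to its boundary, to a null-homotopy through contactomorphisms of $V_L$.

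Lift the latter to $\Sigma\times\R$. We get contact isotopies $g_{\lambda,s}$, $s\in[0,1]$, with $L$-periodic Hamiltonians. They start at the identity, and $g_{\lambda,1}$ is the product of all translates of $f_\lambda$ by multiples of $L$. They move points in the $\R$-direction by less than some constant $C$.

For an integer $n\ge1$, multiply the Hamiltonians by a compactly supported function of the $\R$-coordinate which equals $1$ on $[-C,nL+C]$. Choose these functions so that the left tail does not depend on $n$, and the right tail depends on $n$ only by translation. The time-one maps form a null-homotopic based family in $\Diff(\Sigma\times\R,\zeta)$.

These maps agree with $g_{\lambda,1}$ near $\Sigma\times[0,nL]$, and in particular are the identity near $\Sigma\times\{0,nL\}$. So each of them is the product of $n$ translates of $f_\lambda$, a contactomorphism $l_\lambda$ supported to the left of $0$, and a contactomorphism $r_\lambda$ supported to the right of $nL$. A trajectory which starts to the left of $\Sigma\times0$ stays to the left of $g_{\lambda,s}(\Sigma\times0)$, and so never meets the right tail. Hence $l_\lambda$ does not depend on $n$. Similarly, $r_\lambda$ does not depend on $n$ up to translation. Thus
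$$[l]\,[f]^n\,[r]=1\quad\hbox{in }\pi_m\Diff(\Sigma\times\R,\zeta)\quad\hbox{for all }n\ge1.$$
Comparing $n=1$ and $n=2$, we get $[f]=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
Let $K$ be a Legendrian orbit, and $\xi$ the standard structure. The group $\Diff(S^3,\xi)$ is homotopy equivalent to $\mathrm U(2)$, by \cite{EM21} and \cite{Ha83}. It fibers over the component of $K$, and the fiber is equivalent to $\Diff(V,\xi)$, where $V=S^3\setminus K$; see \cite{FMP}. We must show that this fiber is contractible.

The base of $V$ is an open disc with two cone points, and $\Gamma(\xi)$ is a line which separates them. So we are in case (O), and $\xi\in\UT(V)$. By \cite{Ha99}, $\Diff(V)$ has contractible components and $\pi_0\Diff(V)=\Z$. A generator is the meridional twist along a torus surrounding $K$. It can be chosen equivariant, and then it covers the Dehn twist about the end of the base.

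No non-zero power of this Dehn twist preserves the compactly supported isotopy class of $\Gamma(\xi)$. By Theorem \ref{thm:seifert}, $\Diff(V,\xi)$ is therefore contained in the identity component of $\Diff(V)$. By Corollary \ref{cor:groups} it is contractible.
\end{proof}

\end{document}
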